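\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,amsfonts}
\usepackage{enumerate}

\title{The KKL inequality for Gaussian dilations\\ of symmetric convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\scal}[2]{\langle #1, #2 \rangle}

\begin{document}

\maketitle

\begin{abstract}
We prove the Kahn--Kalai--Linial inequality for convex influences, conjectured by De, Nadimpalli and Servedio. The method also shows that every norm in the $\ell$-position is superconcentrated at the optimal rate, and it confirms a small ball conjecture of Lata\l a and Oleszkiewicz.
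\end{abstract}

\section{Introduction}\label{sec.intro}

Let $\gamma$ be the standard Gaussian measure on $\R^n$ and let $K$ be a symmetric convex set. How well the norm with unit ball $K$ concentrates depends on how fast $\gamma(tK)$ grows with $t$. By the S-inequality of R.~Lata\l a and K.~Oleszkiewicz \cite{LO1}, the growth is slowest for a strip. A strip depends on a single direction, so one expects a much better bound when no direction matters much to $K$. To make this precise, write
\begin{equation}\label{eq.inf}
 I(K) = \frac{\dd}{\dd t}\gamma(tK)\bigg|_{t=1} = \sum_{i=1}^n I_{e_i}(K), \qquad I_\theta(K) = \int_K \big(1 - \scal{x}{\theta}^2\big)\,\dd\gamma(x).
\end{equation}
Up to normalization, $I_\theta(K)$ is the \emph{convex influence} of the unit vector $\theta$, introduced by A.~De, S.~Nadimpalli and R.~Servedio \cite{DNS}. They proved that if $\gamma(K) = 1/2$ and all influences are at most a small number $\delta$, then $I(K) \geq c\sqrt{\ln(1/\delta)}$. They conjectured that the square root can be removed, which would match the theorem of J.~Kahn, G.~Kalai and N.~Linial \cite{KKL} for Boolean functions. To our knowledge their bound has not been improved.

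We prove the conjecture, for sets of any measure. One step resembles an idea of P.~Nayar and T.~Tkocz \cite{NT}. For unconditional sets they split the derivative into one term per coordinate, as in \eqref{eq.inf}, and show that each term dominates the entropy of the indicator of the complement along that coordinate. For general convex sets this is false. It becomes true, in every direction, for the indicator of $K$ smoothed by Gaussian noise. We apply the resulting bound to all the directions in a net of the polar set of $K$.

The same argument removes an unconditionality assumption from a theorem of K.~Tikhomirov \cite{Tik}. He showed that an unconditional norm in the $\ell$-position has relative Gaussian fluctuations of order at most $1/\ln n$. G.~Paouris and P.~Valettas \cite{PV1} obtained this for a specially constructed linear image of an arbitrary norm. We show that the $\ell$-position itself always works.

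Section \ref{sec.pre} contains the conjecture and the tools we need. In Section \ref{sec.res} we prove it and then treat the $\ell$-position. In the Appendix we sum the directional bound over a basis, as is done in \cite{NT}, and obtain Conjecture 1 of \cite{LO2} on small ball probabilities.

\section{Preliminaries}\label{sec.pre}

The letters $c, C, C_0, C_1$ stand for positive universal constants, and the first two may change from line to line. We write $G$ for a random vector with law $\gamma$, $|\cdot|$ for the Euclidean norm and $\|\cdot\|_p$ for the norm of $L^p(\gamma)$.

Let $\KK$ be the class of closed symmetric convex sets $K \neq \R^n$ with nonempty interior. For $K \in \KK$ let $\|\cdot\|_K$ be its gauge, $K^\circ$ its polar, and $\|y\|_{K^\circ} = \sup_{x \in K}\scal{x}{y} \in [0,\infty]$. We denote by $r(K)$ the inradius of $K$ and put
\[
 \ell(K) = \E\|G\|_K, \qquad V(K) = \gamma(K)\big(1-\gamma(K)\big), \qquad \delta(K) = \max_{|\theta| = 1} I_\theta(K).
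\]
The gauge is $1/r(K)$-Lipschitz and $K^\circ$ lies in the ball of radius $1/r(K)$. Moreover, $K$ lies in a strip $\{|\scal{x}{\theta}| \leq r(K)\}$ with $|\theta| = 1$, whence
\begin{equation}\label{eq.lr}
 \ell(K)\,r(K) \geq \sqrt{2/\pi}.
\end{equation}
Formula \eqref{eq.inf} follows by differentiating $\gamma(tK) = (2\pi)^{-n/2}\int_K t^ne^{-t^2|x|^2/2}\dd x$. It also gives $I(tK) = t\frac{\dd}{\dd t}\gamma(tK)$. The problem posed in \cite{DNS} is the following.

\begin{conj*}
Every $K \in \KK$ satisfies $I(K) \geq c\,V(K)\ln\big(V(K)/\delta(K)\big)$.
\end{conj*}

Let $P_sf(x) = \E f(e^{-s}x + \sqrt{1-e^{-2s}}\,G)$ be the Ornstein--Uhlenbeck semigroup. If $f = \sum_{j \geq 0} f_j$ is the Hermite expansion of $f \in L^2(\gamma)$, then $P_sf = \sum e^{-sj}f_j$, the coordinates of $\nabla f_j$ belong to the chaos of order $j-1$, and $\|\nabla f_j\|_2^2 = j\|f_j\|_2^2$. For $|f| \leq 1$ we have
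\begin{equation}\label{eq.grad}
 \nabla P_sf(x) = \frac{\E\, Gf(e^{-s}x + \sqrt{1-e^{-2s}}\,G)}{\sqrt{e^{2s}-1}}, \qquad |\nabla P_sf| \leq \frac{1}{\sqrt{s}}.
\end{equation}
We shall use four classical results.
\begin{enumerate}[(A)]
 \item \emph{Hypercontractivity} \cite[Chapter 5]{Jan}. A polynomial $q$ of degree at most $d$ satisfies $\|q\|_p \leq (p-1)^{d/2}\|q\|_2$ for $p \geq 2$.
 \item \emph{Sudakov's inequality} \cite[Theorem 3.18]{LT}. For $K \in \KK$ and $R \geq 1$, the set $K^\circ$ contains a Euclidean $\varepsilon$-net of cardinality at most $e^R$, where $\varepsilon = C_0\ell(K)/\sqrt{R}$.
 \item \emph{Isoperimetry and concentration} \cite{Led}. The Gaussian boundary measure of $K$ is at least $cV(K)\sqrt{\ln(1/V(K))}$. If $f$ is $1$-Lipschitz and $M$ is the mean or the median of $f(G)$, then each of the events $\{\pm(f(G) - M) \geq t\}$, $t > 0$, has probability at most $e^{-t^2/2}$.
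 \item \emph{The Brascamp--Lieb inequality} \cite{BL}. If $\mu = e^{-W}\dd x$ is a probability measure with $W$ smooth and $\nabla^2W$ positive definite, then $\mathrm{Var}_\mu\psi \leq \int\scal{(\nabla^2W)^{-1}\nabla\psi}{\nabla\psi}\dd\mu$ for smooth $\psi \in L^2(\mu)$.
\end{enumerate}

Our first observation relates influences to the inradius. Estimates of this kind lie behind the square root bound of \cite{DNS}.

\begin{prop}\label{prop.inradius}
Let $K \in \KK$ and $|\theta| = 1$. Then $0 \leq I_\theta(K) \leq \gamma(K)$, and
\begin{equation}\label{eq.strip}
 K \subset \{|\scal{x}{\theta}| \leq a\} \quad \Longrightarrow \quad I_\theta(K) \geq e^{-a^2/2}\gamma(K).
\end{equation}
Furthermore,
\begin{equation}\label{eq.iso}
 I(K) \geq c\,r(K)V(K)\sqrt{\ln(1/V(K))}.
\end{equation}
\end{prop}
\begin{proof}
Let $\gamma_1$ be the standard Gaussian measure on $\R$, with density $\varphi$, and let $g(y)$ be the Gaussian measure of $\{z \in \theta^\perp \ | \ z + y\theta \in K\}$ in $\theta^\perp$. The function $g$ is even and log-concave, so both $g(y)$ and $1-y^2$ are non-increasing in $|y|$. If $g$ vanishes outside $[-a,a]$, Chebyshev's integral inequality yields
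\[
 I_\theta(K) = \int_{-a}^a g(y)(1-y^2)\,\dd\gamma_1(y) \geq \gamma(K)\frac{2a\varphi(a)}{\gamma_1([-a,a])} \geq \gamma(K)e^{-a^2/2}.
\]
On the whole line the same argument gives $I_\theta(K) \geq 0$, and the upper bound is clear. Finally, $(1+\eta)K$ contains the $\eta r(K)$-neighbourhood of $K$, so \eqref{eq.iso} follows from (C).
\end{proof}

The second observation says that $I(K)$ controls the gradient of the smoothed indicator in the dual norm.

\begin{prop}\label{prop.dual}
For $K \in \KK$ and $s > 0$ we have $\int\|\nabla P_s\1_K\|_{K^\circ}\dd\gamma \leq I(K)$.
\end{prop}
\begin{proof}
For $\eta > 0$ put $g_\eta(x) = \min\{1, (1+\eta-\|x\|_K)_+/\eta\}$. The gradient of the gauge belongs to $K^\circ$ wherever it exists, so $\|\nabla g_\eta\|_{K^\circ} \leq \eta^{-1}\1_{(1+\eta)K\setminus K}$ almost everywhere. Since $\nabla P_sg_\eta = e^{-s}P_s\nabla g_\eta$ and $\|\cdot\|_{K^\circ}$ is a supremum of linear functions,
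\[
 \int\|\nabla P_sg_\eta\|_{K^\circ}\dd\gamma \leq \int\|\nabla g_\eta\|_{K^\circ}\dd\gamma \leq \frac{\gamma((1+\eta)K) - \gamma(K)}{\eta}.
\]
By \eqref{eq.grad}, $\nabla P_sg_\eta \to \nabla P_s\1_K$ pointwise as $\eta \to 0$. It remains to use the lower semicontinuity of $\|\cdot\|_{K^\circ}$ and Fatou's lemma.
\end{proof}

\section{Main result}\label{sec.res}

Since $\gamma(K) \geq V(K)$, the Conjecture is contained in the next theorem.

\begin{thm}\label{thm.main}
For every $n$ and every $K \in \KK$,
\[
 I(K) \geq c\,\gamma(K)\big(1-\gamma(K)\big)\ln\frac{\gamma(K)}{\delta(K)}.
\]
\end{thm}

The logarithm cannot be improved. For the cube of measure $1/2$, the derivative $I(K)$ is of order $\ln n$ and all influences are equal to $I(K)/n$.

The first step is an inequality for a single direction. It is equivalent to a covariance estimate along the F\"ollmer process due to R.~Eldan and D.~Mikulincer \cite{EM}. We give a direct proof.

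\begin{lm}\label{lm.direction}
Let $K \in \KK$, $|\theta| = 1$, $s > 0$ and $\rho = e^{-s}$. Then $u = P_s\1_K$ satisfies
\begin{equation}\label{eq.direction}
 \int\frac{(\partial_\theta u)^2}{u}\,\dd\gamma \leq \frac{\rho^4}{1-\rho^2}\,I_\theta(K).
\end{equation}
\end{lm}
\begin{proof}
The function $u$ is smooth, positive and even, and it is log-concave by Pr\'ekopa's theorem. Put $\beta = \rho^2/(1-\rho^2)$. The function $u(x)e^{\beta|x|^2/2}$ is the Laplace transform of a positive measure, so it is log-convex. Thus the eigenvalues of $H = -\nabla^2\ln u$ lie in $[0,\beta]$. For such an eigenvalue $\lambda$ we have $\lambda^2/(1+\lambda) \leq \rho^2\lambda$.

The function $\psi = \partial_\theta\ln u$ is odd and Lipschitz, with $\nabla\psi = -H\theta$. In particular the left side of \eqref{eq.direction}, which is $J = \int\psi^2u\,\dd\gamma$, is finite. Apply (D) to $\psi$ and the even probability measure $u\,\dd\gamma/\gamma(K)$. We get
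\[
 J \leq \int\scal{(\Id+H)^{-1}H\theta}{H\theta}\,u\,\dd\gamma \leq \rho^2\int\scal{H\theta}{\theta}\,u\,\dd\gamma = \rho^2\Big(J - \int\partial_\theta^2u\,\dd\gamma\Big).
\]
Integrating by parts twice and using the symmetry of $P_s$, we find
\[
 -\int\partial_\theta^2u\,\dd\gamma = \int\big(1-\scal{x}{\theta}^2\big)u\,\dd\gamma = \rho^2I_\theta(K).
\]
Hence $(1-\rho^2)J \leq \rho^4I_\theta(K)$.
\end{proof}

By the one-dimensional logarithmic Sobolev inequality, the left side of \eqref{eq.direction} is at least twice the average entropy of $u$ on lines parallel to $\theta$. So Lemma~\ref{lm.direction} is a counterpart of the coordinatewise entropy bound of \cite{NT}. Smoothing is needed: for the strip $\{|x_1+\ldots+x_n| \leq \sqrt{n}\}$, the average entropy of the indicator along a coordinate is of order $n^{-1/2}$, while the influence is of order $n^{-1}$.

Set $s_0 = \frac12\ln 2$ and $\kappa(K) = \max_{|\theta|=1}\|\partial_\theta P_{s_0}\1_K\|_2$. As $u \leq 1$, the lemma gives
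\begin{equation}\label{eq.kappa}
 \|\partial_\theta P_{s_0}\1_K\|_2^2 \leq I_\theta(K), \qquad \kappa(K)^2 \leq \delta(K).
\end{equation}
We now combine many directions. As in \cite{KKL}, low and high degrees are treated separately, the former by hypercontractivity. Coverings and the Gaussian width of the set of gradients have been used for related purposes in \cite{Cha, Eld, DNOS}. Here the mesh of the net is adapted to the degree.

\begin{lm}\label{lm.multi}
For every $K \in \KK$ and $D \geq 1$,
\begin{equation}\label{eq.multi}
 V(K) \leq C\left(\frac{\ell(K)}{D} + \frac{1}{r(K)\sqrt{D}}\right)I(K) + Ce^{3D}\kappa(K).
\end{equation}
\end{lm}
\begin{proof}
We drop $K$ from the notation. Let $\1_K = \sum_{j\geq0}h_j$ be the Hermite expansion. For $d \in \{1,2,4,8,\ldots\}$ put $V_d = \sum_{d/2<j\leq d}\|h_j\|_2^2$, so that $V = \sum_d V_d$. Fix $d$ and define
\[
 U = \nabla P_{1/d}\1_K, \qquad Q = \sum_{j=1}^d e^{-j/d}\nabla h_j, \qquad a(x) = \|U(x)\|_{K^\circ}.
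\]
The field $Q$ is the orthogonal projection of $U$ onto the polynomial fields of degree less than $d$, and
\begin{equation}\label{eq.Q}
 \|Q\|_2^2 = \sum_{j=1}^d je^{-2j/d}\|h_j\|_2^2 \geq \frac{d\,V_d}{2e^2}.
\end{equation}
By \eqref{eq.grad} and Proposition \ref{prop.dual}, we have $|U| \leq \sqrt{d}$ and $\int a\,\dd\gamma \leq I$. Also $|U| \leq a/r$. Therefore $\|Q\|_2^2 \leq \|U\|_2^2 \leq \sqrt{d}\,I/r$, and summing a geometric series gives
\begin{equation}\label{eq.high}
 \sum_{d>D}V_d \leq \frac{CI}{r\sqrt{D}}.
\end{equation}

Now let $d \leq D$. Use (B) with $R = D^3/d^2$ to get an $\varepsilon$-net $N$ of $K^\circ$, where
\[
 N \subset K^\circ, \qquad |N| \leq e^R, \qquad \varepsilon = C_0\,\ell\, d\,D^{-3/2}.
\]
If $0 < a(x) \leq \sqrt{d}/\varepsilon$, let $y(x)$ be the point of $N$ nearest to $U(x)/a(x) \in K^\circ$, with ties broken in a fixed order, and put $\widetilde U(x) = a(x)y(x)$. Otherwise put $\widetilde U(x) = 0$. In both cases $|U-\widetilde U| \leq \min\{\sqrt{d},\varepsilon a\}$, so
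\[
 \|U-\widetilde U\|_2^2 \leq \sqrt{d}\,\varepsilon\int a\,\dd\gamma \leq \sqrt{d}\,\varepsilon I.
\]
On the other hand,
\[
 \|Q\|_2^2 = \int\scal{U}{Q}\,\dd\gamma \leq \frac12\|U-\widetilde U\|_2^2 + \frac12\|Q\|_2^2 + \int\scal{\widetilde U}{Q}\,\dd\gamma.
\]
It follows that
\begin{equation}\label{eq.net}
 \|Q\|_2^2 \leq \sqrt{d}\,\varepsilon I + \frac{2\sqrt{d}}{\varepsilon}\int\max_{y\in N}|\scal{y}{Q}|\,\dd\gamma.
\end{equation}
For each $y \in N$, the function $\scal{y}{Q}$ is a polynomial of degree less than $d$. Since $|y| \leq 1/r$,
\[
 \|\scal{y}{Q}\|_2^2 \leq 2^d\sum_{j\geq1}2^{-j}\|\partial_yh_j\|_2^2 = 2^d\|\partial_yP_{s_0}\1_K\|_2^2 \leq \frac{2^d\kappa^2}{r^2}.
\]
We apply (A) with $p = 2R/d = 2(D/d)^3 \geq 2$ and obtain
\begin{align*}
 \int\max_{y\in N}|\scal{y}{Q}|\,\dd\gamma &\leq \Big(\sum_{y\in N}\|\scal{y}{Q}\|_p^p\Big)^{1/p} \leq e^{R/p}(2p)^{d/2}\,\frac{\kappa}{r} \\
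 &= \big(4e(D/d)^3\big)^{d/2}\,\frac{\kappa}{r} \leq e^{2D}\frac{\kappa}{r},
\end{align*}
where the last step uses $d \leq D$ and $d\ln(D/d) \leq D/e$. Together with \eqref{eq.Q} and \eqref{eq.net} this gives
\[
 V_d \leq C\,\frac{\ell I\sqrt{d}}{D^{3/2}} + C\,\frac{D^{3/2}e^{2D}\kappa}{\ell\, r\,d^{3/2}}.
\]
Sum over the dyadic $d \leq D$, using \eqref{eq.lr} and $D^{3/2} \leq e^D$. The result is at most $C\ell I/D + Ce^{3D}\kappa$. Adding \eqref{eq.high} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $\Lambda = \ln(\gamma(K)/\delta(K))$. Proposition \ref{prop.inradius} shows that $\Lambda \geq 0$ and $r^2 \geq 2\Lambda$. Let $\Lambda_0 \geq 10$ be a universal constant to be chosen below. If $\Lambda \leq \Lambda_0$ or $V \leq e^{-\Lambda/10}$, then $\ln(1/V) \geq \Lambda/\Lambda_0$, because $V \leq 1/4$. In this case the assertion follows from \eqref{eq.iso}.

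Suppose then that $\Lambda > \Lambda_0$ and $V > e^{-\Lambda/10}$. Concentration of the gauge around its mean gives
\[
 e^{-\Lambda/10} < \gamma(K) \leq \exp\big(-r^2(\ell-1)_+^2/2\big) \leq \exp\big(-\Lambda(\ell-1)_+^2\big),
\]
so $\ell \leq 2$. By \eqref{eq.kappa}, $\kappa \leq e^{-\Lambda/2}$. Lemma \ref{lm.multi} with $D = \Lambda/10$ now yields
\[
 V \leq \frac{CI}{\Lambda} + Ce^{-\Lambda/5} \leq \frac{CI}{\Lambda} + Ce^{-\Lambda_0/10}\,V,
\]
with $C$ independent of $\Lambda_0$. Choose $\Lambda_0$ so that the last term is at most $V/2$.
\end{proof}

We turn to norms. A norm on $\R^n$ is in the \emph{$\ell$-position} if, among linear maps $T$ of determinant one, the identity minimizes $\E\|TG\|^2$. Differentiating the density of $TG$ along $T = e^{sA}$, with $A$ symmetric and traceless, shows that then
\begin{equation}\label{eq.position}
 \E\,\|G\|^p\,G\otimes G \quad \text{is a multiple of the identity}
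\end{equation}
for $p = 2$. Minimizing $\E\|TG\|$ gives \eqref{eq.position} for $p = 1$. The condition also holds for every norm invariant under an irreducible group of orthogonal maps.

\begin{thm}\label{thm.norms}
Let a norm on $\R^n$ satisfy \eqref{eq.position} for $p = 1$ or $p = 2$, and let $M$ be the median of $\|G\|$. Then for every $\varepsilon > 0$,
\begin{equation}\label{eq.super}
 \Pp\big(\big|\|G\|-M\big| \geq \varepsilon M\big) \leq C\exp\big(-c\max\{\varepsilon,\varepsilon^2\}\ln n\big).
\end{equation}
\end{thm}
\begin{proof}
We may assume that $M = 1$. Let $B$ be the unit ball, $r = r(B)$ and $F(t) = \gamma(tB)$. The set $B$ has measure $1/2$ and lies in a strip of half-width $r$, so $r \geq 1/2$. By (C), this gives $\E\|G\|^2 \leq C$, and it proves \eqref{eq.super} for bounded $n$. From now on $n$ is large.

Since $I_\theta(tB) = \E(\scal{G}{\theta}^2-1)\1_{\{\|G\|>t\}}$, we have
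\[
 \int_0^\infty pt^{p-1}I_\theta(tB)\,\dd t = \E\,\|G\|^p\big(\scal{G}{\theta}^2-1\big).
\]
By \eqref{eq.position} this does not depend on the unit vector $\theta$. Its sum over an orthonormal basis is $\int_0^\infty pt^pF'(t)\dd t = p\,\E\|G\|^p$. Influences are nonnegative, so
\begin{equation}\label{eq.average}
 \int_{1/2}^3 I_\theta(tB)\,\dd t \leq \frac{C}{n} \qquad \text{for all } |\theta| = 1.
\end{equation}
Take $\theta$ with $B \subset \{|\scal{x}{\theta}| \leq r\}$. By \eqref{eq.strip}, $I_\theta(tB) \geq \frac12e^{-2r^2}$ for $t \in [1,2]$, and therefore $r^2 \geq c\ln n$. In view of (C), this proves \eqref{eq.super} for $\varepsilon > 1/2$.

Next we bound $\kappa(tB)$ for $t \in [1/2,3/2]$. Given a unit vector $\theta$, use \eqref{eq.average} to pick $t' \in [t,t+n^{-3/4}]$ with $I_\theta(t'B) \leq Cn^{-1/4}$. Every $K \in \KK$ satisfies $I(K) \leq \E\big|n-|G|^2\big| \leq \sqrt{2n}$, so $F(t')-F(t) \leq Cn^{-1/4}$. The operator $\partial_\theta P_{s_0}$ is a contraction of $L^2(\gamma)$, since $j2^{-j} \leq 1$. Hence, by \eqref{eq.kappa},
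\[
 \|\partial_\theta P_{s_0}\1_{tB}\|_2 \leq \sqrt{I_\theta(t'B)} + \sqrt{F(t')-F(t)} \leq Cn^{-1/8}.
\]
Thus $\kappa(tB) \leq Cn^{-1/8}$, while $\ell(tB) \leq C$ and $r(tB) \geq c\sqrt{\ln n}$. Lemma \ref{lm.multi} with $D = \frac{1}{48}\ln n$ gives
\begin{equation}\label{eq.ode}
 F(1-F) \leq \frac{C_1F'}{\ln n} + C_1n^{-1/16} \qquad \text{on } [1/2,3/2].
\end{equation}

Let $0 < \varepsilon \leq 1/2$ and $q = 1-F(1+\varepsilon)$. If $q > 4C_1n^{-1/16}$, then $F(1-F) > 2C_1n^{-1/16}$ on $[1,1+\varepsilon]$. By \eqref{eq.ode}, the derivative of $\ln\frac{F}{1-F}$ is then at least $(\ln n)/(2C_1)$ on this interval, and $F(1) = 1/2$ gives $q \leq n^{-\varepsilon/(2C_1)}$. So in either case $q \leq Cn^{-c\varepsilon}$. The same reasoning on $[1-\varepsilon,1]$ bounds $F(1-\varepsilon)$.
\end{proof}

The norm of $\ell_\infty^n$ shows that the order of the exponent in \eqref{eq.super} is optimal, see \cite{PV1}.

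\begin{remark}
The paper \cite{DNS} also conjectures an analogue of Friedgut's junta theorem: $K$ should be within $\varepsilon$ in measure of a set depending on $2^{O(I(K)/\varepsilon)}$ directions. We do not settle that conjecture.
\end{remark}

\appendix

\section{Small ball probabilities in terms of the inradius}

Answering a question of R.~Vershynin, Lata\l a and Oleszkiewicz \cite{LO2} proved that
\[
 \gamma(tK) \leq (2t)^{r(K)^2/4}\gamma(K), \qquad 0 \leq t \leq 1,
\]
whenever $K \in \KK$ and $\gamma(K) \leq 1/2$. Their Conjecture 1 asserts that for every $\alpha \in (0,1)$ the right side can be replaced by $(C(\alpha)t)^{\alpha r(K)^2}\gamma(K)$, once $r(K)$ is large enough in terms of $\alpha$. For later work on Gaussian small ball probabilities see \cite{PV2, Mou}. Lemma \ref{lm.direction} gives the conjecture with $\alpha = 1$ and no restriction on the inradius.

\begin{thm}\label{thm.smallball}
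If $K \in \KK$ and $\gamma(K) \leq 1/2$, then
\[
 \gamma(tK) \leq \big(e^{3/2}t\big)^{r(K)^2}\gamma(K), \qquad 0 \leq t \leq 1.
\]
\end{thm}
\begin{proof}
We first show that every $L \in \KK$ satisfies
\begin{equation}\label{eq.width}
 I(L) \geq \gamma(L)\,r(L)^2\big(\ell(L)-1\big)_+^2.
\end{equation}
(This can also be deduced from the convex domination theorem of G.~Harg\'e \cite{Har}.) Put $u_s = P_s\1_L$ and $m(s) = \int\|x\|_L\,u_s(x)\,\dd\gamma(x)$. Then $m$ is continuous on $[0,\infty)$, $m(0) \leq \gamma(L)$, and $m(s) \to \gamma(L)\ell(L)$ as $s \to \infty$. We integrate by parts, apply the Cauchy--Schwarz inequality, and sum \eqref{eq.direction} over an orthonormal basis. For $s > 0$ this gives
\begin{align*}
 m'(s) = -\int\scal{\nabla\|\cdot\|_L}{\nabla u_s}\,\dd\gamma &\leq \frac{\sqrt{\gamma(L)}}{r(L)}\left(\int\frac{|\nabla u_s|^2}{u_s}\,\dd\gamma\right)^{1/2} \\
 &\leq \frac{\sqrt{\gamma(L)I(L)}}{r(L)}\cdot\frac{e^{-2s}}{\sqrt{1-e^{-2s}}}.
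\end{align*}
The last factor has integral one over $(0,\infty)$, and \eqref{eq.width} follows.

The median of $\|G\|_K$ is at least $1$. By a theorem of S.~Kwapie\'n \cite{Kwa}, the mean of a convex function of $G$ is at least its median, so $\ell(K) \geq 1$. For $0 < \tau \leq 1$ apply \eqref{eq.width} to $L = \tau K$, which has $r(L) = \tau r(K)$ and $\ell(L) \geq 1/\tau$. We get
\[
 \tau\frac{\dd}{\dd\tau}\ln\gamma(\tau K) \geq r(K)^2(1-\tau)^2.
\]
Since $\int_t^1(1-\tau)^2\frac{\dd\tau}{\tau} \geq \ln\frac1t - \frac32$, integration finishes the proof.
\end{proof}

\begin{remark}
No $\alpha > 1$ is admissible. If $K$ is the Euclidean ball of measure $1/2$ in $\R^n$, then $\gamma(tK) \geq t^n\gamma(K)$ for $t \leq 1$, while $r(K)^2/n \to 1$ as $n \to \infty$.
\end{remark}

\end{document}
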